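\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\cH{\mathcal H}
\def\cC{\mathcal C}
\def\cA{\mathcal A}
\def\e{\varepsilon}
\def\n{\nabla}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Id}{Id}

\title{Caffarelli's contraction theorem in free probability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Brenier maps between convex multi-matrix models converge as the size of the matrices tends to infinity, and that the limit is the gradient of a convex function of noncommuting variables which obeys Caffarelli's bound. This yields free optimal transport for uniformly convex potentials, with no smallness assumption, and the convergence of the classical Wasserstein distances to the distance of Biane and Voiculescu. As an application, a free Gibbs law with almost extremal variances is close to a free product with a semicircular factor.
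\end{abstract}

\maketitle

\section{Introduction}

Let $\nu=e^{-U}dx$ and $\mu=e^{-V}dx$ be probability measures on $\R^n$ with finite second moments. Exactly one coupling of $\nu$ and $\mu$ minimizes the mean square distance, and it is carried by the graph of the gradient of a convex function \cite{Br}. This gradient is the \emph{Brenier map}, and the minimal cost is $W_2(\nu,\mu)^2$. For a continuous function $f$ on a Hilbert space we write $D^2f\ge a$ if $f-\frac a2|\cdot|^2$ is convex, and $D^2f\le b$ if $\frac b2|\cdot|^2-f$ is convex. The following estimate \cite{Caf} (see also \cite{CP,FGP}) does not involve the dimension.

\begin{theorem}[Caffarelli]\label{thm:caf}
Let $U,V:\R^n\to\R$ satisfy $0\le D^2U\le\beta$ and $D^2V\ge c>0$. Then the Brenier map $\n\varphi$ from $\nu$ to $\mu$ satisfies $0\le D^2\varphi\le L:=\sqrt{\beta/c}$.
\end{theorem}

De Philippis and Figalli \cite{DF} read this bound as the convexity of a second function, $\frac L2|x|^2-\varphi$, and turned that convexity into rigidity and stability statements. We use the same function in the proof of Theorem \ref{thm:split}. To control the Brenier map while the dimension tends to infinity, we need the standard inequality
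\begin{equation}\label{eq:key}
f(x')\ge f(x)+\langle\n f(x),x'-x\rangle+\frac1{2b}|\n f(x')-\n f(x)|^2\qquad\text{if }0\le D^2f\le b,
\end{equation}
which is valid in every Hilbert space.

We now describe the noncommutative setting. Fix $d\ge1$. A \emph{tracial algebra} is a von Neumann algebra $M$ with a faithful normal tracial state $\tau$. Let $\cH(M):=L^2(M,\tau)_{sa}^d$, with $\langle x,y\rangle=\sum_j\tau(x_jy_j)$ and norm $\|\cdot\|_2$, and set $\|x\|_\infty:=\max_j\|x_j\|$. The \emph{law} of $x\in M_{sa}^d$ is the functional $q\mapsto\tau(q(x))$ on noncommutative polynomials. The laws of all tuples with $\|x\|_\infty\le R$ form a set $\Sigma_R$, compact and metrizable for the convergence of moments. The distance of Biane and Voiculescu \cite{BV} is
\[
d_W(\lambda,\lambda'):=\inf\big\{\|x-y\|_2:\ x\text{ has law }\lambda,\ y\text{ has law }\lambda'\big\},
\]
where the \emph{coupling} $(x,y)$ may lie in any tracial algebra.

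A \emph{tracial function} assigns to each $x\in M_{sa}^d$, for every $M$, a real number that depends only on the law of $x$. Such a function $f$
\begin{itemize}
\item[-] is \emph{weakly continuous} if it is continuous on each $\Sigma_R$;
\item[-] is \emph{$c$-convex} if $f-\frac c2\|\cdot\|_2^2$ is convex on $M_{sa}^d$ for every $M$;
\item[-] belongs to $\cC(a,b)$, where $0\le a\le b<\infty$, if for every $M$ it extends continuously to $\cH(M)$ with $a\le D^2f\le b$.
\end{itemize}
In the last case $\n f$ is $b$-Lipschitz, and for bounded $x$ the entries of $\n f(x)$ belong to the von Neumann algebra $W^*(x)$ generated by $x$ (Lemmas \ref{lem:jensen} and \ref{lem:norm}).

A \emph{potential} is a weakly continuous tracial function that is $c$-convex for some $c>0$. It is \emph{polynomial} if it equals $\tau(v(x))$ for a self-adjoint polynomial $v$. An example is $\frac12\|x\|_2^2+t\,\tau\big((\sum_jx_j^2)^2\big)$ for any $t\ge0$.

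Let $\cH_N:=\cH(M_N(\mathbb C))$, with the normalized trace $\tr$. This is a Euclidean space of dimension $dN^2$. The \emph{matrix model} of a potential $V$ is the probability measure
\[
\mu_N^V:=Z_N^{-1}e^{-N^2V(x)}\,dx\qquad\text{on }\cH_N .
\]
We say that random tuples $X_N$ \emph{converge} to $X$ if $\mathbb P(\|X_N\|_\infty\le R)\to1$ for some $R$, and $\tr q(X_N)\to\tau(q(X))$ in probability for every $q$. Samples of $\mu^V_N$ converge, and the limit law $\lambda_V$ is the \emph{free Gibbs law} of $V$. This is known for polynomial and for semiconcave potentials \cite{GMS,J1}, and our proof gives it in general. When $V=\frac12\|x\|_2^2$, a sample is a tuple $G_N$ of independent GUE matrices, and the limit is a free semicircular family $S$.

Guionnet and Shlyakhtenko \cite{GS} found a free analogue of the Brenier map from $S$ to $\lambda_V$ when $V$ is a small perturbation of the quadratic potential. Their work leaves two problems for general convex potentials:
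\begin{itemize}
\item[-] \emph{Existence}: Is $\lambda_V$ the image of $S$ under the gradient of a convex function, and does this map realize the distance $d_W$?
\item[-] \emph{Convergence}: Do the Brenier maps and the Wasserstein distances of the matrix models converge to their free counterparts?
\end{itemize}
We answer both affirmatively. The first theorem constructs the map.

\begin{theorem}[Contraction]\label{thm:main}
Let $U\in\cC(\alpha,\beta)$ be a potential with $\alpha>0$, let $V$ be a $c$-convex potential, and set $L:=\sqrt{\beta/c}$. Let $X_N$ have distribution $\mu_N^U$, let $X$ have law $\lambda_U$, and let $T_N$ be the Brenier map from $\mu_N^U$ to $\mu_N^V$. Then there is $\varphi\in\cC(0,L)$ such that
\[
\big(X_N,T_N(X_N)\big)\quad\text{converges to}\quad\big(X,\n\varphi(X)\big).
\]
In particular $\n\varphi(X)$ has law $\lambda_V$, and the free Gibbs law of every $1$-convex potential is the image of $S$ under the $1$-Lipschitz gradient of a convex tracial function.
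\end{theorem}

The constant $L$ is attained by quadratic potentials. The second theorem says that the map is optimal among all couplings, including those which cannot be approximated by matrices.

\begin{theorem}[Optimality]\label{thm:opt}
\leavevmode
\begin{enumerate}
\item[(i)] In the setting of Theorem \ref{thm:main}, $(X,\n\varphi(X))$ is, up to equality in law, the only optimal coupling of $\lambda_U$ and $\lambda_V$. Every coupling $(X',Y')$ satisfies
\[
\|Y'-\n\varphi(X')\|_2^2\le L\big(\|X'-Y'\|_2^2-d_W(\lambda_U,\lambda_V)^2\big).
\]
\item[(ii)] For any two potentials, $W_2(\mu_N^U,\mu_N^V)\to d_W(\lambda_U,\lambda_V)$ as $N\to\infty$.
\item[(iii)] For any two polynomial potentials, the optimal coupling $(X,Y)$ of $\lambda_U$ and $\lambda_V$ is unique in law, each of $X,Y$ is the image of the other under the Lipschitz gradient of a convex tracial function, and $W^*(X)=W^*(Y)$.
\end{enumerate}
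\end{theorem}

\begin{remark}
Taking $U$ quadratic in (iii) shows that the optimal map identifies the von Neumann algebra of $\lambda_V$ with the free group factor $W^*(S)$. All our statements are at the level of von Neumann algebras. We do not claim that $\n\varphi(S)$ is a convergent power series in $S$, as it is in the perturbative case \cite{GS}.
\end{remark}

With the contraction at hand, the splitting phenomenon of \cite{DF} has a free version with no dependence on $d$. We write $\Var(y):=\tau(y^2)-\tau(y)^2$.

\begin{theorem}[Splitting]\label{thm:split}
Let $V$ be a $1$-convex potential, let $Y$ have law $\lambda_V$, and let $k\le d$. Then $\Var(Y_i)\le1$ for all $i$, and
\[
d_W(\lambda_V,\lambda)^2\le3\sum_{i=1}^k\big(1-\Var(Y_i)\big).
\]
Here $\lambda$ is the free product of the law of $(S_i+\tau(Y_i))_{i\le k}$ and the law of $(Y_j)_{j>k}$.
\end{theorem}

We close with the relation to earlier work. Near the quadratic potential, the optimality of the monotone map was proved by Jekel, Li and Shlyakhtenko \cite{JLS}. For classes of convex potentials far from the quadratic one, transport maps were built by Dabrowski, Guionnet and Shlyakhtenko \cite{DGS} and by Jekel \cite{J2}. Those maps come from flows and are not constructed as gradients or as optimal maps. Gangbo, Jekel, Nam and Shlyakhtenko \cite{GJNS} developed Kantorovich duality for $d_W$ in terms of convex tracial functions, and showed that optimal couplings can require algebras with no matrix approximations. For general matrix models the Wasserstein distances need not converge to $d_W$ \cite{J3}. In one variable, a free contraction map is used by Diez \cite{D1}. To our knowledge, for $d\ge2$ Theorems \ref{thm:main} and \ref{thm:opt} were known only in the perturbative regime. The rigidity contained in Theorem \ref{thm:split} is close to the free Obata theorem of \cite{D2}, and square-root estimates in the classical setting are due to Courtade and Fathi \cite{CF}.

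Several ingredients of the proof are borrowed. The approximation of matrix functions on operator norm balls, the norm bounds for equivariant Lipschitz maps, and the alternation of heat flow and inf-convolution follow Jekel \cite{J1,J2}. Lemma \ref{lem:jensen} and the proof of Theorem \ref{thm:opt}(i) are in the spirit of \cite{GJNS}. Hessian bounds for entropic transport come from \cite{FGP,CP}, the rate $1/k$ for Sinkhorn's algorithm from \cite{Le}, and the stability of Lipschitz Brenier maps from \cite{Gi}. The new point is that a number of Sinkhorn steps independent of $N$ approximates $T_N$, and that each step can be reproduced, with the same Hessian bounds, in all tracial algebras at once.

\section{Proof of Theorem \ref{thm:main}}

We use the following standard facts. The norms $\|G_N\|_\infty$ have bounded moments of all orders, and $\mathbb P(\|G_N\|_\infty\le3)\to1$. If $x_N\in\cH_N$ are deterministic, bounded in $\|\cdot\|_\infty$, and converge to $x$, then $(x_N,G_N)$ converges to $(x,S)$ with $S$ free from $x$ \cite{AGZ}. If $\mu=e^{-W}dx$ is a probability measure with $D^2W\ge K>0$, then the relative entropy satisfies \cite{BGL}
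\begin{equation}\label{eq:lsi}
\frac K2\,W_2(\rho,\mu)^2\le\Ent(\rho|\mu)\le\frac1{2K}\int\Big|\n\log\frac{d\rho}{d\mu}\Big|^2d\rho .
\end{equation}
Finally, amalgamated free products of tracial algebras are tracial, and every tracial algebra embeds in a II$_1$ factor. We write $B_R:=\{x\in\cH_N:\|x\|_\infty\le R\}$.

The first four lemmas concern tracial functions.

\begin{lemma}\label{lem:jensen}
Let $A\subset M$ be tracial algebras, and let $E_A$ be the trace-preserving conditional expectation. If $h$ is convex and weakly continuous on $\Sigma_R$, then $h(E_Ay)\le h(y)$ whenever $\|y\|_\infty\le R$. If $h\in\cC(0,b)$, the same holds for all $y\in\cH(M)$, and the gradients of $h$ in $\cH(A)$ and in $\cH(M)$ agree at every point of $\cH(A)$.
\end{lemma}

\begin{proof}
Let $y$ be bounded, and let $y^{(1)},y^{(2)},\dots$ be its copies in the free product of countably many copies of $M$ amalgamated over $A$. The tuples $y^{(i)}-E_Ay$ are orthogonal. So the averages $\frac1m\sum_{i\le m}y^{(i)}$ converge to $E_Ay$ in $\|\cdot\|_2$, and also in law, since their operator norms are at most $\|y\|_\infty$. By convexity, $h$ is at most $h(y)$ at each average, and we pass to the limit. For $h\in\cC(0,b)$ the inequality extends to $\cH(M)$ by density. If $p$ is the gradient at $x$ in $\cH(A)$, then $h(y)\ge h(E_Ay)\ge h(x)+\langle p,y-x\rangle$ for all $y\in\cH(M)$, so $p$ is also the gradient in $\cH(M)$.
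\end{proof}

\begin{lemma}\label{lem:norm}
Let $M$ be a matrix algebra or a II$_1$ factor, and let $F:\cH(M)\to\cH(M)$ be $b$-Lipschitz and commute with conjugation by unitaries. Then
\[
\|F(x)\|_\infty\le\|F(0)\|_2+4b\sqrt d\,\|x\|_\infty .
\]
The same bound holds for $F=\n f$, with $f\in\cC(0,b)$, in every tracial algebra.
\end{lemma}

\begin{proof}
Let $y$ be an entry of $F(x)$. Suppose that $s<t$ and that the spectral projections of $y$ on $[t,\infty)$ and on $(-\infty,s]$ are nonzero. They dominate nonzero projections $p$ and $q$, respectively, with $p=v^*v$ and $q=vv^*$. The self-adjoint unitary $u:=v+v^*+1-p-q$ exchanges $p$ and $q$, and $\|u-1\|_2=2\sqrt{\tau(p)}$. Hence
\[
2(t-s)\tau(p)\le\tau\big((y-uyu)(p-q)\big)\le b\,\|x-uxu\|_2\sqrt{2\tau(p)}\le4\sqrt2\,b\sqrt d\,\|x\|_\infty\tau(p).
\]
So the spectrum of $y$ has diameter at most $3b\sqrt d\|x\|_\infty$. Since $|\tau(y)|\le\|F(0)\|_2+b\sqrt d\|x\|_\infty$, the bound follows. For the last claim, embed $M$ in a II$_1$ factor and use Lemma \ref{lem:jensen}.
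\end{proof}

\begin{lemma}\label{lem:grad}
Let $f^1,\dots,f^r\in\cC(0,b)$ be weakly continuous, and let $x_m\to x$ in law with $\sup_m\|x_m\|_\infty<\infty$. Then $(x_m,\n f^1(x_m),\dots,\n f^r(x_m))$ converges in law to $(x,\n f^1(x),\dots,\n f^r(x))$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:norm} these tuples are bounded. Let $(x,y^1,\dots,y^r)$ be a subsequential limit, and let $M$ be the algebra it generates. The inequality $f^i(x_m+z)\ge f^i(x_m)+\langle\n f^i(x_m),z\rangle$ passes to the limit when $z$ is a fixed self-adjoint polynomial expression in the whole tuple. Such expressions are dense in $\cH(M)$, so $y^i=\n f^i(x)$.
\end{proof}

\begin{lemma}\label{lem:inf}
Let $h$ be convex and weakly continuous on $\Sigma_R$, and let $\delta>0$. Then
\[
Q_{\delta,R}h(x):=\inf\Big\{h(y)+\frac1{2\delta}\|x-y\|_2^2:\ y\in M_{sa}^d,\ \|y\|_\infty\le R\Big\},\qquad x\in\cH(M),
\]
defines a weakly continuous element of $\cC(0,1/\delta)$. As $\delta\to0$ it tends to $h$ uniformly on $\Sigma_R$.
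\end{lemma}

\begin{proof}
For bounded $x$, Lemma \ref{lem:jensen} lets us restrict to $y$ with entries in $W^*(x)$, so the value depends only on the law of $x$. The function is locally bounded on $\cH(M)$. It is convex as a partial infimum of a convex function, and $\frac1{2\delta}\|x\|_2^2-Q_{\delta,R}h(x)$ is a supremum of affine functions. Thus $Q_{\delta,R}h\in\cC(0,1/\delta)$.

Let $x_m\to x$ in some $\Sigma_{R'}$. If $y_m$ are almost minimizers, then $(x_m,y_m)$ converges in law along a subsequence to some $(x,y)$, and $y$ is a competitor for $x$. This gives lower semicontinuity. Conversely, a competitor $y$ with entries in $W^*(x)$ is a $\|\cdot\|_2$-limit of tuples $\chi(P(x))$, where $P$ is a tuple of self-adjoint polynomials and $\chi$ truncates each entry to $[-R,R]$. Using $\chi(P(x_m))$ as a competitor for $x_m$ gives upper semicontinuity.

Finally, by compactness of $\Sigma_R$, the function $h$ is bounded and uniformly continuous for $\|\cdot\|_2$ on tuples of norm at most $R$, uniformly in $M$. This gives the last claim.
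\end{proof}

Next we collect what we need about matrix models. Let $V$ be a $c$-convex potential. Its minimum point on $\cH_N$ is unique, hence invariant under conjugation, hence a scalar tuple $y_V\in\R^d$ that does not depend on $N$. Set $R_V:=|y_V|+1+14\sqrt{d/c}$.

\begin{lemma}\label{lem:model}
Let $Y_N$ have distribution $\mu_N^V$.
\begin{enumerate}
\item[(i)] $\E\|Y_N-y_V\|_2^2\le d/c$, the norms $\|Y_N\|_\infty$ have bounded moments of all orders, and $\mu_N^V(B_{R_V-1})\to1$.
\item[(ii)] If $V'$ is a $c$-convex potential with $|V-V'|\le\eta<c/4$ on $\Sigma_{R_V}$, then
\[
\limsup_{N\to\infty}W_2(\mu_N^V,\mu_N^{V'})\le2\sqrt{\eta/c}.
\]
For each $\eta\in(0,c/4)$ there is such a $V'$ in $\cC(c,b)$, for some $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Integration by parts gives $d=\E\langle\n V(Y_N),Y_N-y_V\rangle\ge c\,\E\|Y_N-y_V\|_2^2$. The Brenier map $T$ from the distribution of $G_N$ to $\mu_N^V$ is $c^{-1/2}$-Lipschitz by Theorem \ref{thm:caf}, and it commutes with conjugation by uniqueness. Since $\E\|G_N\|_2^2=d$, we get $\|T(0)\|_2\le|y_V|+2\sqrt{d/c}$. Lemma \ref{lem:norm} applied to $T$ completes the proof of (i).

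For (ii), on the unit sphere of $\R^d$ around $y_V$ we have $V'\ge V(y_V)+c/2-\eta>V'(y_V)$. So $|y_{V'}-y_V|<1$, and by (i) both measures give mass $1-o(1)$ to $B_{R_V}$. Let $\rho$ be $\mu_N^{V'}$ conditioned on $B_{R_V}$. Then $\Ent(\rho|\mu_N^{V'})=o(1)$ and $\Ent(\rho|\mu_N^V)\le2\eta N^2+o(1)$, and we apply \eqref{eq:lsi} with $K=cN^2$. For the last claim, take $V'=\frac c2\|\cdot\|_2^2+Q_{\delta,R_V}(V-\frac c2\|\cdot\|_2^2)$ with $\delta$ small.
\end{proof}

We now compare functions of matrices with tracial functions. Let $f_N:\cH_N\to\R$ be convex and invariant under conjugation. We write $(f_N)\approx_\eta f$ if there are constants $c_N$ such that
\[
\limsup_{N\to\infty}\ \sup_{B_R}|f_N-c_N-f|\le\eta\qquad\text{for every }R.
\]
In that case the gradients $\n f_N(0)$, when they exist, are scalar tuples by invariance, and they are bounded in $N$ by convexity.

Let $\cA(a,b)$ be the set of invariant sequences with $a\le D^2f_N\le b$ such that, for every $\eta>0$, there is a weakly continuous $f\in\cC(a,b)$ with $(f_N)\approx_\eta f$. Sums and rescalings of such sequences are again of this kind, with the corresponding Hessian bounds. We shall show that the logarithmic Laplace transform also acts on these classes.

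For $h:\cH_N\to\R$ with $0\le D^2h\le b$, set
\begin{gather*}
P_\delta h(x):=\E\,h(x+\sqrt\delta\,G_N),\qquad Q_\delta h(x):=\min_y\Big\{h(y)+\frac1{2\delta}\|x-y\|_2^2\Big\},\\
C_th(x):=-N^{-2}\log\E\,e^{-N^2h(x+\sqrt t\,G_N)} .
\end{gather*}
The operator $P_\delta$ preserves the Hessian bounds, and $0\le D^2Q_\delta h\le b/(1+\delta b)$.

\begin{lemma}\label{lem:trotter}
If $\delta=t/m$, then $0\le(Q_\delta P_\delta)^mh-C_th\le db^2t^2/(2m)$ on all of $\cH_N$. In particular $0\le D^2C_th\le b/(1+tb)$.
\end{lemma}

\begin{proof}
Let $z$ be the minimum point in the definition of $Q_\delta P_\delta h(x)$, so that $p:=(x-z)/\delta=\n P_\delta h(z)$. Write $G_N=\xi/N$, where $\xi$ has the standard Gaussian distribution $\gamma$ on $\cH_N$, and put
\[
u(\xi):=N\sqrt\delta\,\langle p,\xi\rangle-N^2h(z+\sqrt\delta\,\xi/N).
\]
Moving the center of the Gaussian from $x$ to $z$ gives $C_\delta h(x)=\frac1{2\delta}\|x-z\|_2^2-N^{-2}\log\E e^u$. Therefore
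\[
N^2\big(Q_\delta P_\delta h(x)-C_\delta h(x)\big)=\log\E e^u-\E u=\Ent(\gamma|\gamma_u),
\]
where $\gamma_u$ is the probability measure proportional to $e^u\gamma$. We have $-b\delta\le D^2u\le0$ and $\E\n u=0$. By \eqref{eq:lsi} for $\gamma_u$ and the Gaussian Poincar\'e inequality,
\[
\Ent(\gamma|\gamma_u)\le\tfrac12\E\|\n u\|_2^2\le\tfrac12\,dN^2b^2\delta^2 .
\]
This is the case $m=1$. The operators $C_t$ form a semigroup, preserve order and commute with the addition of constants, so the errors of the $m$ steps add up. The Hessian bounds hold for $(Q_\delta P_\delta)^mh$, and we let $m\to\infty$.
\end{proof}

\begin{lemma}\label{lem:laplace}
Let $\e>0$, and let $(g_N)\in\cA(a,b)$ with $a>0$. Then the functions
\[
\Lambda_\e g_N(x):=\frac\e{N^2}\log\int_{\cH_N}e^{N^2(\langle x,y\rangle-g_N(y))/\e}\,dy
\]
form a sequence in $\cA(1/b,1/a)$.
\end{lemma}

\begin{proof}
Since $\Lambda_\e g(x)=\e\Lambda_1(g/\e)(x/\e)$, we may assume $\e=1$. Set $h_N:=g_N-\frac a2\|\cdot\|_2^2$, $b':=b-a$ and $t:=1/a$. Completing the square gives
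\[
\Lambda_1g_N(x)=\frac{\|x\|_2^2}{2a}-C_th_N(x/a)+\text{const}.
\]
As $\frac1a-\frac1{a^2}\frac{b'}{1+tb'}=\frac1b$, it suffices to prove that $(C_th_N)\in\cA(0,b'/(1+tb'))$.

For a weakly continuous $h\in\cC(0,b')$, define $P_\delta h(x):=h(x+\sqrt\delta S)$, with $S$ free from $M$. This is again a weakly continuous element of $\cC(0,b')$. Define $Q_\delta h$ as on matrices, minimizing over $\cH(M)$. By Lemma \ref{lem:jensen}, the minimum point $J(x)$ does not change when $M$ is enlarged. The map $J=(\Id+\delta\n h)^{-1}$ is $1$-Lipschitz, commutes with conjugation, and satisfies $\|J(0)\|_2\le\delta\|\n h(0)\|_2$. By Lemma \ref{lem:norm}, for each $R$ there is $R'$ such that $Q_\delta h=Q_{\delta,R'}h$ on $\Sigma_R$. So, by Lemma \ref{lem:inf}, $Q_\delta h$ is a weakly continuous element of $\cC(0,b'/(1+\delta b'))$.

We claim that
\begin{equation}\label{eq:PQ}
(h_N)\approx_\eta h\quad\Longrightarrow\quad(P_\delta h_N)\approx_\eta P_\delta h\quad\text{and}\quad(Q_\delta h_N)\approx_\eta Q_\delta h .
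\end{equation}
For $Q_\delta$, the argument just given shows that for $x\in B_R$ the minimum points for both $h_N$ and $h$ lie in a ball $B_{R'}$, with $R'$ independent of $N$. For $P_\delta$, take any $x_N\in B_R$ and pass to a subsequence along which their laws converge. On the event $\|G_N\|_\infty\le3$ we may replace $h_N-c_N$ by $h$ with an error of at most $\eta+o(1)$. The complementary event contributes $o(1)$, because $|h_N(z)-c_N|\le C(1+\|z\|_2^2)$ for large $N$. Finally, $h(x_N+\sqrt\delta G_N)-P_\delta h(x_N)\to0$ in probability, by asymptotic freeness and weak continuity. This proves \eqref{eq:PQ}.

Given $\eta$, choose $h$ with $(h_N)\approx_\eta h$, and choose $m$ so that the error in Lemma \ref{lem:trotter} is at most $\eta$. With $\delta=t/m$, iterating \eqref{eq:PQ} gives $(C_th_N)\approx_{2\eta}(Q_\delta P_\delta)^mh$. The latter function is a weakly continuous element of $\cC(0,b'/(1+tb'))$.
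\end{proof}

The last lemma produces almost transport maps inside the class $\cA(0,L)$.

\begin{lemma}\label{lem:sinkhorn}
Let $U,V,L$ be as in Theorem \ref{thm:main}. For every $w>0$ there is $(f_N)\in\cA(0,L)$ such that
\[
\limsup_{N\to\infty}W_2\big((\n f_N)_\#\mu_N^U,\ \mu_N^V\big)\le w .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:model}(ii) we may assume that $V\in\cC(c,b)$ for some $b$. We drop the index $N$ and write $\nu=\mu_N^U$, $\mu=\mu_N^V$ and $\kappa=N^2/\e$. Starting from $f_0=0$, define Sinkhorn's iterates
\begin{align*}
g_k(y)&:=\kappa^{-1}\log\int e^{\kappa(\langle x,y\rangle-f_k(x))}d\nu(x),\\
f_{k+1}(x)&:=\kappa^{-1}\log\int e^{\kappa(\langle x,y\rangle-g_k(y))}d\mu(y).
\end{align*}
Up to constants, $g_k=\Lambda_\e(f_k+\e U)$ and $f_{k+1}=\Lambda_\e(g_k+\e V)$. Suppose that $f_k$, as a sequence in $N$, belongs to $\cA(0,L)$. Then Lemma \ref{lem:laplace} gives $g_k\in\cA\big(\frac1{L+\e\beta},\frac1{\e\alpha}\big)$. By the choice of $L$,
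\[
\frac1{L+\e\beta}+\e c\ge\frac1L-\frac{\e\beta}{L^2}+\e c=\frac1L ,
\]
so a second application gives $f_{k+1}\in\cA(0,L)$. Thus $f_k\in\cA(0,L)$ for all $k$.

Consider the probability measures
\[
\pi_k:=e^{\kappa(\langle x,y\rangle-f_{k+1}(x)-g_k(y))}\,\nu\otimes\mu,\qquad
\pi_k':=e^{\kappa(\langle x,y\rangle-f_k(x)-g_k(y))}\,\nu\otimes\mu .
\]
The marginals of $\pi_k$ are $\nu$ and $\mu^k:=e^{\kappa(g_{k+1}-g_k)}\mu$. Those of $\pi'_k$ are $\nu^k:=e^{\kappa(f_{k+1}-f_k)}\nu$ and $\mu$. The conditional law of $y$ given $x$ is the same for $\pi_k$ and $\pi_k'$, and that of $x$ given $y$ is the same for $\pi_k$ and $\pi'_{k+1}$. Relative entropy decreases under taking marginals, so
\begin{equation}\label{eq:mono}
\Ent(\nu|\nu^{k+1})\le\Ent(\pi_k|\pi'_{k+1})=\Ent(\mu^k|\mu)\le\Ent(\pi_k|\pi_k')=\Ent(\nu|\nu^k).
\end{equation}
Put $I_k:=\int f_k\,d\nu+\int g_k\,d\mu$. Then
\[
\kappa(I_k-I_{k+1})=\Ent(\nu|\nu^k)+\Ent(\mu|\mu^k)\ge\Ent(\nu|\nu^k).
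\]
Let $\bar x,\bar y$ be the means of $\nu,\mu$. Since $\pi_k'$ has mass one, Jensen's inequality gives $I_k\ge\langle\bar x,\bar y\rangle$. Since $g_0(0)=0$, $\n g_0(0)=\bar x$ and $D^2g_0\le1/(\e\alpha)$, we also have $I_0\le\langle\bar x,\bar y\rangle+m_2/(2\e\alpha)$. Here $m_2:=\sup_N\int\|y\|_2^2\,d\mu$, which is finite by Lemma \ref{lem:model}(i). Summing over the steps and using \eqref{eq:mono} and \eqref{eq:lsi}, we obtain
\[
\Ent(\mu^k|\mu)\le\frac{\kappa\,m_2}{2\e\alpha(k+1)},\qquad W_2(\mu^k,\mu)^2\le\frac{m_2}{c\,\alpha\,\e^2(k+1)} .
\]

Under $\pi_k$, the conditional law of $y$ given $x$ has mean $\n f_{k+1}(x)$ and covariance $\kappa^{-1}D^2f_{k+1}(x)\le L/\kappa$. As $\cH_N$ has dimension $dN^2$, it follows that
\[
W_2\big((\n f_{k+1})_\#\nu,\mu^k\big)^2\le\e dL .
\]
Both estimates are uniform in $N$. We conclude by taking first $\e$ small and then $k$ large.
\end{proof}

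\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\nu_N=\mu_N^U$ and $T_N=\n\varphi_N$. By Theorem \ref{thm:caf}, $0\le D^2\varphi_N\le L$.

We first show that $T_N$ is close to the map given by Lemma \ref{lem:sinkhorn}. Let $w_N$ be the distance estimated there. By gluing couplings we find random $Z,Z'$, both with distribution $\nu_N$, such that $\E\|\n f_N(Z)-T_N(Z')\|_2^2=w_N^2$. We apply \eqref{eq:key} to $\varphi_N$, use the convexity of $f_N$, and take expectations. The values of the two functions cancel, and we get
\[
\frac1{2L}\E\|T_N(Z)-T_N(Z')\|_2^2\le\E\langle T_N(Z'),Z'-Z\rangle,\qquad\E\langle\n f_N(Z),Z'-Z\rangle\le0 .
\]
Subtract the second quantity from the right side of the first inequality. By Lemma \ref{lem:model}(i), the result is at most $2w_N\sqrt{d/\alpha}$. Therefore
\begin{equation}\label{eq:stab}
\|T_N-\n f_N\|_{L^2(\nu_N)}\le w_N+2(Lw_N)^{1/2}(d/\alpha)^{1/4}.
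\end{equation}

Now let $f\in\cC(0,L)$ be weakly continuous, with $(f_N)\approx_\eta f$. For $x\in B_R$ put $p:=\n f_N(x)-\n f(x)$. By Lemma \ref{lem:norm}, $x+p/L$ lies in a ball $B_{R'}$ with $R'$ independent of $N$. Since $f_N$ is convex and $D^2f\le L$,
\[
\frac{\|p\|_2^2}{2L}\le(f_N-f)(x+p/L)-(f_N-f)(x)\le2\eta+o(1).
\]
On all of $\cH_N$ we have $\|p\|_2\le C(1+\|x\|_2)$. So Lemma \ref{lem:model}(i) gives $\limsup_N\|\n f_N-\n f\|^2_{L^2(\nu_N)}\le4L\eta$. Together with \eqref{eq:stab}, this produces weakly continuous functions $f^j\in\cC(0,L)$, normalized by $f^j(0)=0$, such that
\begin{equation}\label{eq:approx}
\limsup_{N\to\infty}\|T_N-\n f^j\|_{L^2(\nu_N)}\le2^{-j}\qquad\text{for all }j\ge1 .
\end{equation}

Suppose for the moment that $X_N$ converges to some tuple $X$. By Lemma \ref{lem:grad} and \eqref{eq:approx},
\[
\|\n f^j(X)-\n f^l(X)\|_2\le2^{-j}+2^{-l},
\]
so $\n f^j(X)$ converges in $\cH(W^*(X))$ to some $Y$. In particular $\n f^j(0)$ is bounded in $j$, and the bounds of Lemma \ref{lem:norm} for $\n f^j$ are uniform in $j$. Hence $Y$ is bounded. By Lemma \ref{lem:model}(i), $\|T_N(X_N)\|_\infty\le R_V$ with probability tending to one. On bounded tuples every moment is Lipschitz for $\|\cdot\|_2$. So \eqref{eq:approx} and Lemma \ref{lem:grad} imply that $(X_N,T_N(X_N))$ converges to $(X,Y)$.

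Our temporary assumption holds when $U=\frac12\|\cdot\|_2^2$. That case shows that the matrix model of every potential converges. Hence the assumption holds for every $U$.

It remains to define $\varphi$. The functions $f^j$ are bounded on bounded subsets of each $\cH(M)$, uniformly in $j$. Let $\varphi$ be their pointwise limit along a fixed free ultrafilter. It is tracial, locally bounded, and inherits both convexity inequalities, so $\varphi\in\cC(0,L)$. Passing to the limit in $f^j(x)\ge f^j(X)+\langle\n f^j(X),x-X\rangle$ gives $Y=\n\varphi(X)$.
\end{proof}

\section{Proof of Theorem \ref{thm:opt}}

For part (iii) we need to modify a polynomial potential outside a ball. The construction is a version of the regularization of Lasry and Lions \cite{LL}.

\begin{lemma}\label{lem:poly}
Let $V$ be a $c$-convex polynomial potential, and let $R>0$. There is a potential $V'\in\cC(c,b)$, for some $b$, which agrees with $V$ on $\Sigma_R$.
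\end{lemma}

\begin{proof}
Let $W:=V-\frac c2\|\cdot\|_2^2$. Its gradient $F$ is a polynomial map. Choose $K$ such that on $\{\|z\|_\infty\le4R\}$, in every tracial algebra, $\|F\|_\infty\le K$ and $F$ is $K$-Lipschitz for both $\|\cdot\|_\infty$ and $\|\cdot\|_2$. Fix $\delta>0$ with $\delta K\le\frac12\min\{1,R\}$.

For $\|y\|_\infty<3R$, the equation $z=y+\delta F(z)$ has a unique solution $z(y)$ with $\|z(y)\|_\infty\le4R$. It is a $C^1$ function of $y$ and, by Picard iteration, a uniform limit in operator norm of polynomial maps. Hence
\[
h(y):=W(z(y))-\frac\delta2\|F(z(y))\|_2^2
\]
is a weakly continuous tracial function on $\Sigma_{2R}$. Differentiating gives $\n h(y)=F(z(y))$.

The operator $A:=DF(z(y))$ is symmetric on $\cH(M)$, with $0\le A\le K$. If $\zeta$ is the derivative of $z$ in the direction $\xi$, then $\xi=\zeta-\delta A\zeta$. So the second derivative of $h$ in that direction is $\langle A\zeta,\zeta-\delta A\zeta\rangle\ge0$, and $h$ is convex.

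If $\|x\|_\infty\le R$, then $y:=x-\delta F(x)$ satisfies $\|y\|_\infty\le2R$, $z(y)=x$ and $\n h(y)=(x-y)/\delta$. Thus $y$ attains the infimum defining $Q_{\delta,2R}h(x)$, and the value is $h(y)+\frac\delta2\|F(x)\|_2^2=W(x)$. By Lemma \ref{lem:inf}, we can take $V':=\frac c2\|\cdot\|_2^2+Q_{\delta,2R}h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opt}]
(i) Let $Y:=\n\varphi(X)$, and let $(X',Y')$ be any coupling. Since $Y$ and $Y'$ have the same law, we can amalgamate $W^*(X)$ and $W^*(X',Y')$ over $W^*(Y)\cong W^*(Y')$. So we may assume that $Y'=Y$. As $\varphi$ is tracial, $\varphi(X')=\varphi(X)$, and also $\|X'\|_2=\|X\|_2$. Hence \eqref{eq:key} gives
\[
\frac1{2L}\|\n\varphi(X')-Y\|_2^2\le\langle Y,X-X'\rangle=\frac12\big(\|X'-Y\|_2^2-\|X-Y\|_2^2\big).
\]
This shows at once that $(X,Y)$ is optimal, that the stated inequality holds, and that every optimal coupling has the form $(X',\n\varphi(X'))$.

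(ii) If $U\in\cC(\alpha,\beta)$ with $\alpha>0$, then Theorem \ref{thm:main}, the moment bounds of Lemma \ref{lem:model}(i), and part (i) give
\[
W_2(\mu_N^U,\mu_N^V)^2=\E\|X_N-T_N(X_N)\|_2^2\longrightarrow\|X-Y\|_2^2=d_W(\lambda_U,\lambda_V)^2 .
\]
For a general potential $U$ and $w>0$, Lemma \ref{lem:model}(ii) provides $U'$ of this kind with $\limsup_NW_2(\mu_N^{U'},\mu_N^U)\le w$. By the case just proved, $d_W(\lambda_{U'},\lambda_U)\le w$. The triangle inequalities for $W_2$ and $d_W$ now give
\[
\limsup_{N\to\infty}\big|W_2(\mu_N^U,\mu_N^V)-d_W(\lambda_U,\lambda_V)\big|\le2w ,
\]
and $w$ is arbitrary.

(iii) Apply Lemma \ref{lem:poly} to $V$ with $R=R_V$. By Lemma \ref{lem:model}(ii) with $\eta=0$ and part (ii), $\lambda_{V'}=\lambda_V$. Replace $U$ by $U'$ in the same way. Part (i) applies to both $(U',V')$ and $(V',U')$. So the optimal coupling is unique, and it satisfies $Y=\n\varphi(X)$ and $X=\n\tilde\varphi(Y)$ with $\varphi,\tilde\varphi\in\cC(0,b)$ for some $b$. By Lemma \ref{lem:jensen}, $W^*(X)=W^*(Y)$.
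\end{proof}

\section{Proof of Theorem \ref{thm:split}}

\begin{proof}[Proof of Theorem \ref{thm:split}]
By Theorem \ref{thm:main} we may take $Y=\n\varphi(S)$ with $\varphi\in\cC(0,1)$. As in \cite{DF}, consider $\psi:=\frac12\|\cdot\|_2^2-\varphi$, which also belongs to $\cC(0,1)$. Put $Z:=\n\psi(S)=S-Y$. We claim that
\begin{equation}\label{eq:var}
\Var(Z_i)\le\tau(Z_iS_i)\le1-\Var(Y_i)\qquad\text{for all }i .
\end{equation}

Let $Z^N:=G_N-T_N(G_N)$. The Jacobian $A$ of $\Id-T_N$ is symmetric with $0\le A\le1$, so $A^2\le A$. Let $(e_a)$ be an orthonormal basis of the $i$-th component of $\cH_N$. The Gaussian Poincar\'e inequality and integration by parts give
\[
\E\|Z^N_i-\E Z^N_i\|_2^2\le N^{-2}\sum_a\E\|Ae_a\|_2^2\le N^{-2}\sum_a\E\langle Ae_a,e_a\rangle=\E\tr(Z_i^NG_{N,i}).
\]
The matrix $\E Z_i^N$ is scalar by invariance, so the left side is at least $\E\|Z_i^N-\tr Z_i^N\|_2^2$. Letting $N\to\infty$ proves the first inequality in \eqref{eq:var}. The second follows from it, because $1-\Var(Y_i)=2\tau(Z_iS_i)-\Var(Z_i)$. In particular $\Var(Y_i)\le1$.

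Set $\e:=\sum_{i\le k}(1-\Var(Y_i))$. Let $S'$ be obtained from $S$ by replacing its first $k$ entries with a semicircular family free from $S$. Put $Y':=\n\varphi(S')$ and $Z':=\n\psi(S')$. We have $\psi(S')=\psi(S)$, and $\tau(Z_iS_i')=0$ for $i\le k$ by freeness. So \eqref{eq:key} applied to $\psi$, together with \eqref{eq:var}, gives
\[
\tfrac12\|Z-Z'\|_2^2\le\langle Z,S-S'\rangle=\sum_{i\le k}\tau(Z_iS_i)\le\e .
\]
The tuple $Y'$ has the same law as $Y$ and is free from $S_1,\dots,S_k$. Hence
\[
\tilde Y:=\big(S_1+\tau(Y_1),\dots,S_k+\tau(Y_k),Y'_{k+1},\dots,Y'_d\big)
\]
has law $\lambda$. Finally,
\[
\|Y-\tilde Y\|_2^2=\sum_{i\le k}\Var(Z_i)+\sum_{j>k}\|Z_j-Z_j'\|_2^2\le3\e .\qedhere
\]
\end{proof}

\end{document}
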